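\documentclass[11pt]{article}
\usepackage[textwidth=500pt,textheight=650pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\gh}{\mathfrak g}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}

\title{The XY model on a high-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How is the total spin of a critical ferromagnet with continuous symmetry distributed on a large torus of dimension $d>4$? We answer this question for the nearest-neighbour XY model in every dimension $d\ge5$. Let $V$ be the volume of the torus and let $\beta_c$ be the critical point of $\Z^d$. We prove that at inverse temperature $\beta_c-sV^{-1/2}$, for every real $s$, the total spin divided by $V^{3/4}$ converges to the law on $\R^2$ with density proportional to $\exp(-\lambda|z|^4-as|z|^2)$. This establishes the scaling window and the universal profile predicted by Br\'ezin and Zinn-Justin, including the limit $\pi/2$ for the Binder ratio at $\beta_c$. Earlier results of this kind for multi-component spins required weak coupling. The proof uses no small parameter. It combines the random walk representation, a Cauchy--Schwarz inequality for Ginibre's duplicated variables, and a rigidity property of Lee--Yang measures.
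\end{abstract}

\section{Introduction}

\subsection{The XY model}

Let $r$ be a large even integer, and let $\T=(\Z/r\Z)^d$ be the torus of volume $V=r^d$. A configuration assigns an angle $\theta_x$ to each site, and the spin at $x$ is $S_x=e^{i\theta_x}\in\mathbb C=\R^2$. Put
\[
M=\sum_xS_x,\qquad E=\sum_{xy}\cos(\theta_x-\theta_y),
\]
where the second sum is over nearest-neighbour edges. For $\beta>0$ and $h\ge0$, the expectation $\av{\cdot}_{\beta,h}$ has density proportional to $\exp(\beta E+h\re M)$ with respect to the uniform measure. We omit $h$ when it is zero. The \emph{two-point function} and \emph{susceptibility} are
\[
G^\T_{\beta,h}(x)=\av{S_0\bar S_x}_{\beta,h},\qquad
\chi^\T(\beta)=\sum_xG^\T_\beta(x)=V^{-1}\av{|M|^2}_\beta .
\]
Their counterparts $G^\Z_\beta$ and $\chi^\Z$ on $\Z^d$ are defined as increasing limits over boxes with free boundary conditions. The critical point is $\beta_c=\sup\{\beta:\chi^\Z(\beta)<\infty\}$, and we write $G_c=G^\Z_{\beta_c}$.

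\subsection{Notation}

We write $f\ls g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\ls g\ls f$. Constants depend only on $d$ unless we say otherwise. The symbol $o(1)$ refers to the limit $r\to\infty$ with the other parameters fixed. We set $\Lambda_L=[-L,L]^d\cap\Z^d$ and identify $\T$ with a box centred at $0$. Convolution is denoted by $*$. Finally,
\[
\beta_s=\beta_c-sV^{-1/2},\qquad X=V^{-3/4}M .
\]

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $d\ge5$. There are constants $a,\lambda>0$, depending only on $d$, such that the following holds for every $s\in\R$. Under $\av{\cdot}_{\beta_s}$, as $r\to\infty$ through even integers, $X$ converges in distribution and with all moments to the law on $\R^2$ with density proportional to
\begin{equation}\label{e:law}
\exp\bigl(-\lambda|z|^4-as|z|^2\bigr).
\end{equation}
The constant $a$ is determined by $\lim_{\beta\uparrow\beta_c}(\beta_c-\beta)\chi^\Z(\beta)=1/a$.
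\end{theorem}

The theorem covers the whole window, on both sides of $\beta_c$. It also shows that the window is centred at the critical point of $\Z^d$, since there is no quadratic term when $s=0$. We use the evenness of $r$ only for the infrared bound. Dimension $4$ and spins with three or more components are not treated.

\subsection{Susceptibility and two-point function}

Let $I_k(\sigma)=\int_0^\infty t^ke^{-t^4/4-\sigma t^2/2}\,dt$.

\begin{theorem}\label{thm:chi}
Let $d\ge5$, $s\in\R$ and $\sigma=as/\sqrt\lambda$. As $r\to\infty$,
\begin{equation}\label{e:profile}
V^{-1/2}\chi^\T(\beta_s)\to\frac1{2\sqrt\lambda}\frac{I_3(\sigma)}{I_1(\sigma)},\qquad
\frac{\av{|M|^4}_{\beta_s}}{\av{|M|^2}_{\beta_s}^2}\to\frac{I_5(\sigma)I_1(\sigma)}{I_3(\sigma)^2}.
\end{equation}
The second limit equals $\pi/2$ at $\beta_c$. Moreover, uniformly in $x\in\T$ and with a constant depending on $s$,
\begin{equation}\label{e:plateau}
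G^\T_{\beta_s}(x)=G_c(x)+O(V^{-1/2}).
\end{equation}
\end{theorem}

The limits \eqref{e:profile} are immediate from Theorem~\ref{thm:main}. Since $G_c$ is square summable, its sum over the torus is $o(V^{1/2})$. The last term in \eqref{e:plateau} is therefore a true plateau, whose average height is given by \eqref{e:profile}.

\subsection{The scaling window and earlier work}

Br\'ezin and Zinn-Justin \cite{BZ} predicted that, above four dimensions, an $n$-component ferromagnet on a torus behaves near $\beta_c$ as it does on the complete graph. Only the constant mode has large fluctuations, and its potential is quartic. The formal case $n=0$ is self-avoiding walk. For weakly self-avoiding walk, Michta and Slade \cite{MS} proved that the torus and $\Z^d$ agree up to the edge of a window of width $V^{-1/2}$. They stated the conjectured behaviour inside the window in terms of $I_1$, and explained why their lace expansion does not cross it. The conjecture for general $n$ is formulated in \cite{MPS,LPaS}. Theorem~\ref{thm:main} proves it for the basic model with $n=2$, for which $I_1$ is the normalising constant of the limit law.

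Rigorous results for $n\ge2$ have come from the renormalisation group and concern the weakly coupled $|\varphi|^4$ model. The hierarchical lattice is treated in \cite{MPS,PS}, and Park \cite{Park} obtained the non-Gaussian limit at the critical point on the Euclidean torus. The XY model is the infinite-coupling limit of the two-component $|\varphi|^4$ model, so those methods do not apply to it.

The closest published result without a small parameter is for the Ising model. Liu, Panis and Slade \cite{LPS} found the order of the susceptibility and of the plateau at $\beta_c-CV^{-1/2}$, for a suitable constant $C$, using the switching lemma for random currents. For the XY model on $\Z^d$ with $d\ge5$, Gaussianity of scaling limits and mean-field behaviour go back to Fr\"ohlich \cite{Fr}. We know of no earlier proof that the critical XY susceptibility on the torus has order $V^{1/2}$.

\subsection{Organisation}

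Section~\ref{sec:red} reduces Theorem~\ref{thm:main} to three propositions. The central one says that a change of temperature within the window tilts the limit law by a Gaussian factor. The Lee--Yang property then leaves few possibilities for the limit. This step is a two-component version of Newman's classification \cite{Ne}. The other two propositions eliminate every possibility except \eqref{e:law}.

Section~\ref{sec:walk} presents Ginibre's duplicated variables \cite{Gi} and the random walk representation of Brydges, Fr\"ohlich and Spencer \cite{BFS}. Section~\ref{sec:comp} compares the torus with $\Z^d$ by lifting walks, as is done for other models in \cite{MS,LPS}. The argument in Lemma~\ref{lem:gamma} is a quantitative form of an idea of Messager, Miracle-Sol\'e and Pfister \cite{MMP}.

Section~\ref{sec:local} studies local changes of the couplings. Its second moment argument over many scales is modelled on the mixing proof of Aizenman and Duminil-Copin \cite{AD}, which Panis \cite{Pa} used to obtain the amplitude of the Ising susceptibility. Here the Cauchy--Schwarz inequality replaces the switching lemma. A path version of the duplication for the XY model appears in \cite{EL}. Sections~\ref{sec:const} and~\ref{sec:energy} prove the two remaining propositions.

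\section{Reduction of proof}\label{sec:red}

\subsection{Known inequalities}

We use the following published results.
\begin{itemize}
\item[(F1)] \emph{Ginibre's inequality} \cite{Gi}. With nonnegative couplings and fields, $\av{\cos(\mathbf a\cdot\theta)}$ is nonnegative and increasing in every coupling and field, for each integer vector $\mathbf a$.
\item[(F2)] \emph{Lee--Yang theorem} \cite{DN,LS}. We have $\av{e^{h\re M}}_\beta=\prod_j(1+h^2/y_j^2)$ with real $y_j$. In particular, $\av{e^{h\re M}}_\beta\le\exp(h^2\av{|M|^2}_\beta/4)$ for real $h$.
\item[(F3)] \emph{Infrared bound} \cite{FSS}. For $k\ne0$, we have $0\le\hat G^\T_{\beta,h}(k)\ls\beta^{-1}|k|^{-2}$. Thus $\|G^\T_\beta\|_2^2\ls1+\chi^\T(\beta)^2/V$ when $\beta\gs1$.
\item[(F4)] \emph{Consequences of the Lieb--Rivasseau inequality} \cite{Li,Ri}. For $\beta<\beta_c$, the function $G^\T_\beta$ decays exponentially, uniformly in large $r$, and converges to $G_\beta^\Z$. Also $\chi^\Z(\beta_c)=\infty$. With (F3), it follows that $G_c\in\ell^2(\Z^d)$.
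\item[(F5)] \emph{Messager--Miracle-Sol\'e inequality} (\cite{MM}; see \cite{EL} for the XY model). The function $G^\Z_\beta(x)$ is nonincreasing in each $|x_i|$, and $G_\beta^\Z(x)\le G_\beta^\Z(y)$ if $\|y\|_1\le\|x\|_\infty$.
\end{itemize}
By averaging over $y$ in a box, or in disjoint shells, (F5) gives
\begin{equation}\label{e:mms}
G^\Z_\beta(x)\ls\frac{\chi^\Z(\beta)}{\|x\|_\infty^d},\qquad
\sum_{u\ne0}G^\Z_\beta(x+ru)\ls\frac{\chi^\Z(\beta)}V\quad(x\in\Lambda_{r/4}\text{ in the second bound}).
\end{equation}
We also use three elementary estimates for $\beta\asymp1$, which are proved in Section~\ref{sec:walk}:
\begin{equation}\label{e:elem}
0\le G^\T_{\beta,h}-G^\T_\beta\le(h\chi^\T/2)^2,\qquad
|\partial_\beta(1/\chi^\T)|\ls1,\qquad
\operatorname{Var}_\beta E\ls V+(\chi^\T)^2 .
\end{equation}

\subsection{Three propositions}

The first proposition compares the torus with $\Z^d$ on the high-temperature side of the window.

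\begin{prop}\label{prop:comp}
We have $\chi^\Z(\beta)\asymp(\beta_c-\beta)^{-1}$ for $\beta\in[\beta_c/2,\beta_c)$. There is an $s_0\ge1$ such that, for $s\ge s_0$ and large $r$,
\[
\chi^\T(\beta_s)\asymp V^{1/2}/s,\qquad \chi^\T(\beta_s)/\chi^\Z(\beta_s)=1+O(s^{-2})+o(1).
\]
\end{prop}

The second concerns the four-point coupling
\[
g^\T(\beta)=\frac{2\av{|M|^2}_\beta^2-\av{|M|^4}_\beta}{V\chi^\T(\beta)^4}
=\frac{2\av{|X|^2}_\beta^2-\av{|X|^4}_\beta}{\av{|X|^2}_\beta^4}.
\]
It is essential that the error below is of smaller order than $1/s$.

\begin{prop}\label{prop:const}
There are constants $a,g>0$ such that, for $s\ge s_0$,
\[
-\partial_\beta(1/\chi^\T)(\beta_s)=a+O(s^{-2})+o(1),\qquad g^\T(\beta_s)=g+O(s^{-2})+o(1).
\]
\end{prop}

The third says that the energy responds to a magnetic field as a multiple of $|X|^2$ does. Its error tends to zero at fixed $s$.

\begin{prop}\label{prop:energy}
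Every sequence of periods $r\to\infty$ has a subsequence, and an associated number $a'$, such that for all $s\ge s_0$ and $\eta\ge0$, with $h=\eta V^{-3/4}$,
\[
dV^{1/2}\bigl(G^\T_{\beta_s,h}(e_1)-G^\T_{\beta_s}(e_1)\bigr)
=a'\bigl(\av{|X|^2}_{\beta_s,h}-\av{|X|^2}_{\beta_s}\bigr)+o(1).
\]
\end{prop}

\subsection{Proof of Theorem~\ref{thm:main}}

\emph{Step 1: the centre of the window.}
Integrate the first estimate of Proposition~\ref{prop:const} from $s_0$ to $s$. This gives $V^{1/2}/\chi^\T(\beta_s)=as+O(1)+o(1)$, where $O(1)$ is uniform in $s$. By Proposition~\ref{prop:comp}, the same holds for $\chi^\Z$. The function $\chi^\Z$ is monotone, and the ratio of consecutive volumes tends to $1$. Hence every limit point of $[(\beta_c-\beta)\chi^\Z(\beta)]^{-1}$ as $\beta\uparrow\beta_c$ is $a+O(1/s)$. Since $s$ is arbitrary, the limit exists and equals $a$. A second use of Proposition~\ref{prop:comp} gives
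\begin{equation}\label{e:centre}
1/\av{|X|^2}_{\beta_s}=V^{1/2}/\chi^\T(\beta_s)=as+O(1/s)+o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: a Gaussian tilt.}
Pass to a subsequence as in Proposition~\ref{prop:energy}. With $h=\eta V^{-3/4}$,
\[
\partial_s\log\av{e^{\eta\re X}}_{\beta_s}=-dV^{1/2}\bigl(G^\T_{\beta_s,h}(e_1)-G^\T_{\beta_s}(e_1)\bigr).
\]
For $s\ge s_0$ this is $O(\eta^2)$ by \eqref{e:elem}, and $\av{e^{\eta\re X}}_{\beta_s}\le e^{C\eta^2}$ by (F2). Along a further subsequence, the law of $X$ therefore converges for every $s\ge s_0$, with all exponential moments, to a rotation-invariant law $\nu_s$. By Proposition~\ref{prop:energy} and dominated convergence, the two sides of
\[
\nu_s-\nu_{s_0}=-a'\int_{s_0}^s\bigl(|z|^2-\nu_t(|z|^2)\bigr)\nu_t\,dt
\]
give the same integral to each function $e^{\eta\re z}$. Both sides are rotation invariant, so they are equal. On any bounded disc this is a linear differential equation with a bounded coefficient. Hence
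\begin{equation}\label{e:tilt}
\nu_s(dz)\propto e^{-a'(s-s_0)|z|^2}\nu_{s_0}(dz).
\end{equation}
By \eqref{e:centre}, $\nu_s(|z|^2)$ is positive and tends to $0$ as $s\to\infty$. Thus $a'>0$, and $|z|^2$ is not constant under $\nu_{s_0}$.

\smallskip\noindent\emph{Step 3: rigidity.}
Passing to the limit in (F2) gives $\nu_s(e^{\eta\re z})=e^{b\eta^2}\prod_j(1+\eta^2/y_j^2)$, where $b$ and the $y_j$ depend on $s$. Let $t=a'(s-s_0)$. By \eqref{e:tilt}, the convolution of $\nu_{s_0}$ with the Gaussian density $(t/\pi)e^{-t|z|^2}$ has a density at $w$ proportional to $e^{-t|w|^2}\nu_s(e^{2t|w|\re z})$. Under this convolution, the variable $u=|w|^2$ therefore has a density $e^{-U_t(u)}$ on $(0,\infty)$, with
\[
U_t''(u)=\sum_j(u+a_{j,t})^{-2},\qquad a_{j,t}=y_j^2/4t^2 .
\]
These log-concave laws converge, as $t\to\infty$, to the law of $|z|^2$ under $\nu_{s_0}$. The limit is not a point mass. So it has a log-concave density $e^{-U}$, and $U_t\to U$ locally uniformly in the interior of its support (see, for example, \cite[Proposition~2]{CS}).

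Since $U_t''$ is decreasing, it follows that $U_t''(u_1)$ is bounded for some $u_1>0$. Take a weak limit on $[0,\infty]$ of the measures $\sum_j(u_1+a_{j,t})^{-2}\delta_{a_{j,t}}$. Along a subsequence, $U_t$ then converges on all of $(0,\infty)$, and
\[
U''(u)=2\alpha+ku^{-2}+\sum_j(u+a_j)^{-2},
\]
with $\alpha\ge0$, an integer $k\ge0$, and $a_j>0$ such that $\sum_ja_j^{-2}<\infty$. Here $2\alpha$ is the mass of the weak limit at infinity.

Under $\nu_s$, the law of $t|z|^2$ tends to the Gamma law with parameter $k+1$ as $s\to\infty$. So $\nu_s(|z|^4)/\nu_s(|z|^2)^2\to(k+2)/(k+1)$. This ratio tends to $2$ by Proposition~\ref{prop:const}, and hence $k=0$. Under $\nu_s$, the variable $u=|z|^2$ thus has a log-concave density which near $0$ is proportional to $\exp(-\tau u-\lambda u^2+\kappa u^3+O(u^4))$, where
\[
\tau=a's+b',\qquad \lambda=\alpha+\tfrac12\sum_ja_j^{-2},\qquad\kappa=\tfrac13\sum_ja_j^{-3},
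\]
and $b'$ is a constant. As $\tau\to\infty$, Laplace's method gives
\[
\nu_s(u)=\tau^{-1}-4\lambda\tau^{-3}+18\kappa\tau^{-4}+O(\tau^{-5}),\qquad
\nu_s(u^2)=2\tau^{-2}-20\lambda\tau^{-4}+108\kappa\tau^{-5}+O(\tau^{-6}).
\]
Therefore
\[
\frac1{\nu_s(u)}=\tau+O(\tau^{-1}),\qquad
\frac{2\nu_s(u)^2-\nu_s(u^2)}{\nu_s(u)^4}=4\lambda-\frac{36\kappa}\tau+O(\tau^{-2}).
\]
Comparison with \eqref{e:centre} gives $\tau=as$. Comparison with Proposition~\ref{prop:const} gives $\lambda=g/4$ and $\kappa=0$. So there are no $a_j$, the function $U''$ is constant, and $\nu_s$ is the law \eqref{e:law}. As this does not depend on the subsequence, the theorem holds for $s\ge s_0$.

\smallskip\noindent\emph{Step 4: the rest of the window.}
Let $s_*=\inf\{s:\limsup_rV^{-1/2}\chi^\T(\beta_s)<\infty\}$, and put $Y=V^{-1/2}(E-\av E_{\beta_{s_0}})$. Then
\[
\av{F(X)}_{\beta_s}=\av{F(X)e^{(s_0-s)Y}}_{\beta_{s_0}}\big/\av{e^{(s_0-s)Y}}_{\beta_{s_0}} .
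\]
The logarithm of the denominator has second derivative $V^{-1}\operatorname{Var}_{\beta_s}E$. By \eqref{e:elem}, the denominator is thus bounded on compact subsets of $(s_*,\infty)$. Take a subsequential weak limit of $(X,Y)$. For bounded continuous $F$, the ratio converges to a real-analytic function of $s\in(s_*,\infty)$. This function agrees with the expectation of $F$ under \eqref{e:law} for $s\ge s_0$, and hence for all $s>s_*$. The moments converge by (F2).

If $s_*$ were finite, $\lim_rV^{1/2}/\chi^\T(\beta_s)$ would stay bounded away from $0$ as $s\downarrow s_*$. The bound $|\partial_\beta(1/\chi^\T)|\ls1$ would then contradict the definition of $s_*$. So $s_*=-\infty$. \qed

\medskip
It remains to prove the three propositions, \eqref{e:elem} and \eqref{e:plateau}. From now on $\beta\asymp1$, and we write $G=G^\T_\beta$ and $\chi=\chi^\T(\beta)$.

\section{Duplicated variables and random walks}\label{sec:walk}

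Add a ghost vertex $\gh$, joined to every site, with $\theta_\gh=0$. An \emph{environment} $J$ assigns couplings in $[0,\beta]$ to the lattice edges and in $[0,h]$ to the ghost edges. Its Gibbs weight is $\exp\sum_eJ_e\cos\theta_e$, where $\theta_e=\theta_x-\theta_y$ for $e=xy$. We write $Z(J)$ for its partition function, $\av\cdot_J$ for its expectation, and $G_J(x,y)=\av{S_x\bar S_y}_J$. An environment has \emph{zero field} if its ghost couplings vanish.

\subsection{Ginibre's form}

\begin{lemma}\label{lem:form}
Let $J'\le J$. There is a positive semidefinite Hermitian form on trigonometric polynomials in variables $(\phi_x)$ such that, for $\mathbf a\equiv\mathbf b$ modulo $2$,
\begin{equation}\label{e:form}
(e^{i\mathbf a\cdot\phi},e^{i\mathbf b\cdot\phi})
=\av{\cos\tfrac12(\mathbf a+\mathbf b)\cdot\theta}_J\,\av{\cos\tfrac12(\mathbf a-\mathbf b)\cdot\theta}_{J'} .
\end{equation}
If $J_e$ and $J'_e$ are both multiplied by numbers $j_e\in[0,1]$, then $Z(J)Z(J')\|A\|^2$ decreases, for every polynomial $A$.
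\end{lemma}

\begin{proof}
Take independent configurations $\theta,\theta'$ in the two environments. Substitute $\theta=\phi-\psi$ and $\theta'=\phi+\psi$, which preserves the uniform measure, and let $(A,B)$ be the expectation of $A(\phi)\overline{B(\psi)}$. This gives \eqref{e:form}. The Gibbs weight becomes
\[
\exp\sum_e\bigl[(J_e+J_e')\cos\phi_e\cos\psi_e+(J_e-J'_e)\sin\phi_e\sin\psi_e\bigr]=\sum_Fc_FF(\phi)F(\psi).
\]
Here each $F$ is real, and $c_F$ is a monomial in the numbers $J_e\pm J'_e$ with a positive coefficient. Thus $Z(J)Z(J')\|A\|^2=\sum_Fc_F|\int AF|^2$, which proves both claims.
\end{proof}

\subsection{The random walk representation}

A \emph{walk} $\omega$ consists of a nearest-neighbour path $x_0,\dots,x_n$ and holding times $t_0,\dots,t_n\ge0$. We write $n=n(\omega)$ for its number of jumps. The measure $d\omega$, often left implicit, is counting measure on paths times Lebesgue measure on times.

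For a walk or a finite family of walks $\omega$, let $\ell_x$ be the total time spent at $x$. When all $\ell_x\le1$, put $\kappa_x=\sqrt{1-\ell_x}$, $\kappa_\gh=1$ and $J^\omega_{xy}=\kappa_x\kappa_yJ_{xy}$, and define
\[
w_J(\omega)=\frac{Z(J^\omega)}{Z(J)}\prod_{\text{jumps }e}\frac{J_e}2 .
\]
Otherwise put $w_J(\omega)=0$. We denote by $\av\cdot_{J,\omega}$ the expectation in $J^\omega$ with each $S_x$ replaced by $\kappa_xS_x$, and define $G_{J,\omega}$ accordingly. For smooth $F(S,\bar S)$,
\begin{equation}\label{e:bfs}
\av{S_xF}_J=\int_{\omega\text{ from }x}w_J(\omega)\,\bigl\langle\partial F/\partial\bar S_y+\tfrac12J_{y\gh}F\bigr\rangle_{J,\omega},
\end{equation}
where $y$ is the endpoint of $\omega$ \cite{BFS}. To see this, let $[\cdot]_\rho$ be the average over the circle $|S|^2=\rho$. One checks on monomials that $[SF]_\rho=\int_0^\rho[\partial F/\partial\bar S]_{\rho-t}\,dt$. Apply this identity to $F$ times the Gibbs weight, and iterate. The remainder tends to zero because the total time is at most $V$.

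By iterating \eqref{e:bfs}, the expectation of a monomial is a total weight of families of walks. Each factor $S$ is joined by a walk to a factor $\bar S$ or to the ghost, and each remaining $\bar S$ is joined to the ghost. A final step from $y$ to the ghost has weight $J_{y\gh}/2$. Weights are invariant under reversal of a walk.

We write $w$ for the weight in the homogeneous zero-field environment. The symbol $\iint_{u,v}$ denotes the integral over a walk $\omega_1$ from $u$ and a walk $\omega_2$ from $v$, both with free endpoints. Thus $\iint_{u,v}w_J=\frac12\av{S_uS_v\bar M^2}_J$ in zero field. Two rules will be used throughout.

\smallskip\noindent\emph{Monotonicity.}
By (F1), $Z(J^\omega)/Z(J)$ decreases in every coupling. For $J'\le J$, it follows that
\begin{equation}\label{e:mono}
w_{J'}(\omega)\ge w_J(\omega)\prod_{\text{steps }e}(J'_e/J_e)\ge w_J(\omega)\Bigl(1-\sum_{\text{steps }e}(1-J'_e/J_e)\Bigr).
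\end{equation}
In particular, in any environment,
\begin{equation}\label{e:kill}
\int_{\omega:x\to y}(1-\varepsilon)^{n(\omega)}w_J(\omega)\le G^\T_{(1-\varepsilon)\beta}(y-x).
\end{equation}
Also, a walk which stays in a set $Q$ has at most the weight that it has when $J$ is restricted to $Q$.

\smallskip\noindent\emph{Cutting.}
After the substitution $t_i\mapsto\kappa_{x_i}^2t_i$, the measure $w_J(\omega+\omega')w_J(\omega)^{-1}d\omega'$ becomes $\kappa_x\kappa_yw_{J^\omega}(\omega')d\omega'$, where $x,y$ are the ends of $\omega'$. So several walks, or consecutive pieces of one walk, can be bounded one at a time, each in a smaller environment. We cut either at a jump or within a holding time. The second option gives the identity
\begin{equation}\label{e:root}
\int w_J(\omega)\,\ell_c\,F(\omega)=\iint_{c,c}w_J(\omega_1+\omega_2)F(\omega_1+\omega_2).
\end{equation}

\subsection{First consequences}

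Let $m=\av{S_0}_{\beta,h}$. The two rules give $m\le h\chi/2$. They also show that the field increases any $G_J(x,y)$ by at most $m^2$, and that $\av{S_xS_z\bar S_y^2}_\beta\le2G(x,y)G(z,y)$.

Now apply Cauchy--Schwarz in Lemma~\ref{lem:form} to $e^{i(\phi_x-\phi_z)}$ and $e^{i(\phi_x+\phi_z-2\phi_y)}$, with both environments homogeneous and of zero field. The result is $G(x,y)G(y,z)\le2G(x,z)$. By (F1), $G(x)$ is bounded below for each fixed $x$. So the values of $G$ at neighbouring sites are comparable, and we use this without comment. For example, the zero-field walks from $x$ to $y$ which visit $c$ have total weight $\ls G(x,c)G(c,y)$.

Let $J'\le J$ have zero field, and put $D_c=\sum_{e\ni c}(J_e-J'_e)$. Using \eqref{e:mono} and cutting at the step $e$, we obtain
\begin{equation}\label{e:lip}
0\le G_J(x,y)-G_{J'}(x,y)\ls\sum_cD_c\,G(x,c)G(c,y).
\end{equation}
The same bound holds for $G_J-G_{J,\omega}$, with $\ell_c$ in place of $D_c$. In particular,
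\[
\partial_{J_e}G_J(x,y)\ls G(x,c)G(c,y)\qquad(c\in e).
\]
Summing this bound and using (F3) completes the proof of \eqref{e:elem}.

When $h\ls V^{-3/4}$ and $\chi\ls V^{1/2}$, put $\bar G=G+V^{-1/2}$. Then $m\ls V^{-1/4}$, $G_J\ls\bar G$, $\|\bar G\|_2\ls1$ and $\|\bar G\|_1\ls V^{1/2}$. The proof of \eqref{e:lip}, now including walks to the ghost, gives the following bound. If couplings, fields or spin lengths are decreased only at the sites of a set $D$, then the decrease in $\av{S_x\bar S_y}$ is
\begin{equation}\label{e:liph}
\ls\sum_{c\in D}\bar G(x,c)\bar G(c,y).
\end{equation}

\section{Proof of Proposition~\ref{prop:comp}: Comparison with $\Z^d$}\label{sec:comp}

All environments in this section have zero field, except in the proof of Lemma~\ref{lem:gamma}. For $\beta<\beta_c$, the walk representation and the estimates also hold on $\Z^d$, with $\chi/V$ replaced by $0$. This follows by letting the period tend to infinity and using (F4).

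\subsection{The derivative of the susceptibility}

Define $\delta_J(x)=\chi^{-2}\operatorname{Cov}_J(|M|^2,\cos(\theta_0-\theta_x))$, which is nonnegative by (F1). Write $\delta$ for its homogeneous version. Then $-\partial_\beta(1/\chi)=d\,\delta(e_1)$. By the walk representation,
\begin{equation}\label{e:delta}
\chi^2\delta_J(x)=\iint_{0,x}w_J-\int w_J(\omega)\bigl[G_J(0,x)-G_{J,\omega}(0,x)\bigr].
\end{equation}
We also note an elementary bound. If $\pi$ is a probability distribution on $\T$, then splitting the sum at $|k|=\|\pi\|_2^{2/5}$ gives, since $d\ge5$,
\begin{equation}\label{e:pi}
V^{-1}\sum_{k\ne0}|\hat\pi(k)|^2|k|^{-4}\ls\|\pi\|_2^{2/5}.
\end{equation}

\begin{lemma}\label{lem:gamma}
There is a $c_0>0$ such that the following holds for large $r$. If $\beta\in[\beta_c/4,\beta_c]$ and $\chi^2\le c_0V$, then $\delta(e_1)\gs1$ and $\iint_{0,0}w\gs\chi^2$.
\end{lemma}

\begin{proof}
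By \eqref{e:lip} and cutting, the first term in \eqref{e:delta} is at least $\chi^2(1-C(G*G)(x))$ in the homogeneous case. The second is $\ls\chi^2(G*G)(x)$. Average $G*G$ against $\pi*\pi$, where $\pi$ is uniform on a large fixed box, and use (F3) and \eqref{e:pi}. If $c_0$ is small, we find a site $x$ in a fixed box with $\delta(x)\ge\frac12$. In particular, $\iint_{0,x}w\ge\frac12\chi^2$.

Apply Cauchy--Schwarz to $e^{i(2\phi_0-\phi_y-\phi_{y'})}$ and $e^{i(2\phi_x-\phi_y-\phi_{y'})}$ in zero field, and sum over $y,y'$. This gives $G(x)\iint_{0,x}w\le\iint_{0,0}w$, which proves the second claim.

For the first claim, let $J$ be homogeneous with field $h$, and let $J'$ be homogeneous with zero field. By \eqref{e:form},
\[
2\|\sin(\mathbf a\cdot\phi)\|^2=\av{\cos(\mathbf a\cdot\theta)}_{\beta,h}-\av{\cos(\mathbf a\cdot\theta)}_\beta .
\]
If $\sum_y\mathbf a_y=0$, the right side is $\frac14h^2\operatorname{Cov}_\beta(|M|^2,\cos(\mathbf a\cdot\theta))+O(h^4)$ as $h\downarrow0$. By the walk representation, the covariance is $\ls\|\mathbf a\|_1^2\chi^2$. For neighbours $y,y'$,
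\[
2\bigl(\sin(2\phi_0-\phi_y-\phi_{y'}),\sin(\phi_y-\phi_{y'})\bigr)=G^\T_{\beta,h}(y')G(y)-G^\T_{\beta,h}(y)G(y').
\]
Use Cauchy--Schwarz and let $h\downarrow0$. We obtain $|\delta(y')G(y)-\delta(y)G(y')|\ls\delta(e_1)^{1/2}$. Divide by $G(y)G(y')$ and sum along a shortest path from $0$ to $x$. Since $\delta(0)=0$, this gives $\frac12\le\delta(x)\ls\delta(e_1)^{1/2}$.
\end{proof}

Call $\beta\in[\beta_c/2,\beta_c)$ \emph{admissible} if $\chi^2\le c_0V$. For admissible $\beta$, Lemma~\ref{lem:gamma} and \eqref{e:elem} give $-\partial_\beta(1/\chi)\asymp1$ on $[\beta/2,\beta]$. Thus $\chi^\T((1-\varepsilon)\beta)\ls1/\varepsilon$ for $\varepsilon\le\frac12$. Letting $r\to\infty$ and using (F4), we also obtain $\chi^\Z(\beta)\asymp(\beta_c-\beta)^{-1}$.

\subsection{Long walks}

Let $\beta$ be admissible, and put $P_\varepsilon=\varepsilon G^\T_{(1-\varepsilon)\beta}$. Then $\|P_\varepsilon\|_1\ls1$ and $\hat P_\varepsilon(k)\ls\min\{1,\varepsilon|k|^{-2}\}$. By Fourier inversion,
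\begin{gather}
\|P_\varepsilon*G\|_\infty\ls\varepsilon,\qquad
\|P_\varepsilon*P_\varepsilon*G*G\|_\infty\ls\chi^2/V+\varepsilon^{1/4},\label{e:conv1}\\
\|P_\varepsilon*P_\varepsilon*G\|_\infty\ls\frac\chi V+
\begin{cases}\varepsilon^{3/2}&(d=5)\\ \varepsilon^2|\log\varepsilon|&(d\ge6).\end{cases}\label{e:conv2}
\end{gather}
Let $G_{\ge N}(x)$ be the supremum, over environments, of the total weight of walks from $0$ to $x$ with at least $N$ jumps. Cut such a walk at its $i$th jump, average over $i\le N$, and use \eqref{e:kill}. Doing this once or twice gives
\begin{equation}\label{e:long}
G_{\ge N}\ls P_{1/N}*G,\qquad G_{\ge2N}\ls P_{1/N}*P_{1/N}*G .
\end{equation}
In particular,
\begin{equation}\label{e:tail}
\sum_{x\notin\Lambda_N}G(x)^2\le\|G_{\ge N}\|_2^2\ls N^{-1/4}+\chi^2/V,\qquad
\max_{x\notin\Lambda_N}G(x)\ls1/N .
\end{equation}

\begin{lemma}\label{lem:exit}
Let $\beta$ be admissible and let $Q_x=x+\Lambda_{r/8}$. In any environment, the walks from $x$ to $y$ which leave $Q_x$ have total weight $\ls\Ecal$, where $\Ecal=\chi/V+r^{-d/2-1/20}$. Consequently, restricting the environment to $Q_x$ changes $G_J(x,y)$ by $O(\Ecal)$. Both statements also hold on $\Z^d$.
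\end{lemma}

\begin{proof}
Take $N=\lceil r^{(d+1.8)/4}\rceil$. Walks with at least $2N$ jumps contribute $O(\Ecal)$, by \eqref{e:long} and \eqref{e:conv2}.

Cut each shorter walk at its first exit from $x+\Lambda_k$, where $r/16\le k\le r/8$. The first piece lies in a box, which is a subgraph of $\Z^d$. By monotonicity and \eqref{e:mms}, its weight for a given exit point $z$ is $\ls G^\Z_{(1-1/N)\beta}(z-x)\ls Nr^{-d}$. The second piece has weight $\ls G^\T_{(1-1/N)\beta}(y-z)$, whose sum over all $z$ is $O(N)$. Averaging over $k$ gives the bound $N^2r^{-d-1}\ls r^{-d/2-1/10}$.

The consequence follows from monotonicity and (F1). The proof on $\Z^d$ is the same.
\end{proof}

\subsection{Lifting walks}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
Let $\beta$ be admissible. Identify a torus walk from $0$ with its lift $\omega$ to $\Z^d$, and write $w^\T(\omega)$ and $w^\Z(\omega)$ for the two weights. Let $|\omega|=\sum_x\ell_x$. Define
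\[
Y(\omega)=\sum_{x,y}\sum_{u\ne0}G_c(x-y+ru)^2\,\mathbf 1\{x-y+ru\in\Lambda_{r/4}\},
\]
where $x,y$ range over the sites visited by $\omega$. If $Y$ is less than a small constant, then no visited site is equal or adjacent to a nontrivial periodic image of another. In that case the constraints $\ell\le1$ are the same on the two graphs.

For such $\omega$, interpolate linearly from the homogeneous environment to $J^\omega$. On either graph, $-\log[Z(J^\omega)/Z(J)]$ is the integral of $\sum_e(\beta-J^\omega_e)\av{\cos\theta_e}$ along the interpolation. By Lemma~\ref{lem:exit}, each $\av{\cos\theta_e}$ can be computed in $Q_x$, for $x\in e$, with an error $O(\Ecal)$. The two environments in $Q_x$ differ only near periodic images of $\omega$. By \eqref{e:lip}, applied in the box, we obtain $|\log(w^\T/w^\Z)|\ls\Ecal|\omega|+Y$. After enlarging the constant, it follows that for every $\omega$,
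\[
w^\T\ge w^\Z(1-C\Ecal|\omega|-CY),\qquad w^\Z\ge w^\T(1-C\Ecal|\omega|-CY).
\]

On each graph, the integral of $|\omega|$ is at most the square of the susceptibility. To integrate $Y$, cut at the first visits to $x$ and $y$. On $\Z^d$, the second bound in \eqref{e:mms} gives $\int w^\Z Y\ls\|G_c\|_2^2(\chi^\Z)^3/V$. On the torus, the middle piece must leave the box around its starting point, so Lemma~\ref{lem:exit} gives $\int w^\T Y\ls\|G_c\|_2^2\chi^2\Ecal$. Hence
\begin{equation}\label{e:two}
\chi^\Z\ge\chi(1-C\Ecal\chi),\qquad \chi\ge\chi^\Z\bigl(1-C\Ecal\chi^\Z-C(\chi^\Z)^2/V\bigr).
\end{equation}
Decrease $c_0$ so that the first inequality implies $\chi\le2\chi^\Z$ for large $r$. Choose $s_0$ so large that $4\chi^\Z(\beta_{s_0})^2<c_0V$. Since $\beta_c/2$ is admissible for large $r$, continuity in $\beta$ shows that every $\beta\in[\beta_c/2,\beta_{s_0}]$ is admissible. The proposition now follows from \eqref{e:two}, after a further increase of $s_0$.
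\end{proof}

\begin{proof}[Proof of \eqref{e:plateau}]
For $s\ge s_0$, Lemma~\ref{lem:exit} compares $G^\T_{\beta_s}(x)$ and $G^\Z_{\beta_s}(x)$ with the same quantity in $Q_0$. So they differ by $O(V^{-1/2})$. By \eqref{e:lip}, $\partial_\beta G(x)\ls\|G\|_2^2$ on both graphs. This is bounded on $\Z^d$ for $\beta<\beta_c$. It is bounded on the torus in any fixed part of the window, by Theorem~\ref{thm:main} and (F3). Integration in $\beta$ completes the proof.
\end{proof}

\section{Local changes of the couplings}\label{sec:local}

From now on $\beta=\beta_s$ with $s\ge s_0$. Thus $\chi^2/V\ls s^{-2}$, and $\chi\to\infty$.

A \emph{profile} $j$ is a family of multipliers in $[0,1]$ for the lattice and ghost edges of $\Z^d$, all but finitely many of which equal $1$. Consider zero-field environments $J$ which equal $\beta j$ on each fixed box for large $r$. For fixed $x,y$,
\begin{equation}\label{e:loc}
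G_J(x,y)\to G_{c,j}(x,y),
\end{equation}
where $G_{c,j}$ is the free two-point function on $\Z^d$ with couplings $\beta_cj$. Indeed, by \eqref{e:long}, restricting $J$ to $\Lambda_{2N}$ changes $G_J(x,y)$ by $O(1/N)$ once $x\in\Lambda_N$. By interpolation, $w_J(\omega)$ also converges for each fixed walk or family $\omega$. None of these limits depends on $s$.

\subsection{One walk leaving the modified region}

\begin{lemma}\label{lem:f}
For each $\varepsilon>0$, there is a finitely supported function $f:\Z^d\to[0,\varepsilon]$ with
\[
\sum_xf(x)G_c(x)=1,\qquad 2\sum_{x,x'}f(x)f(x')G_c(x)G_c(x'-x)\le1+\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $f=n^{-1}\sum_{k=1}^nf_k$, where $f_k$ is the indicator of $\Lambda_{L_k}$ divided by $\sum_{x\in\Lambda_{L_k}}G_c(x)$. By (F4), $\max f_k\to0$ as $L_k\to\infty$. Put
\[
I_{kl}=\sum_{x,x'}f_k(x)G_c(x)f_l(x')G_c(x'-x).
\]
By (F5), the sum of $G_c$ over a translate of $\Lambda_L$ is largest for $\Lambda_L$ itself. Hence $I_{kl}\le1$. Also $I_{kl}\le(\max f_k)\|f_l\|_1\|G_c\|_2^2$. Choose the $L_k$ to grow so quickly that this is at most $1/n$ whenever $k>l$. Then $2n^{-2}\sum_{k,l}I_{kl}\le1+2/n$. Take $n$ and $L_1$ large.
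\end{proof}

\begin{prop}\label{prop:one}
To each profile $j$ there corresponds a number $\psi(j)\in[0,1]$, with $\psi(1)=1$, such that the following holds for all $s\ge s_0$ and $\eta\ge0$. Let $h=\eta V^{-3/4}$ and $\bar u=V^{-2}\av{|M|^2}_{\beta,h}$. Given profiles $j,j'$, let $J(y)$ be the homogeneous environment with field $h$, multiplied by $j$ and by the translate of $j'$ by $y$. Then
\begin{equation}\label{e:one}
\sum_y\bigl|G_{J(y)}(0,y)-\psi(j)\psi(j')\bar u\bigr|=o(V^{1/2}).
\end{equation}
\end{prop}

\begin{proof}
Constants may depend on $s,\eta,j,j'$, but not on $\varepsilon$. Note that $\bar u\asymp V^{-1/2}$. Write $u=G^\T_{\beta,h}$, and take $f$ from Lemma~\ref{lem:f}. Use Lemma~\ref{lem:form}, with $J'$ obtained from $J$ by removing the field, and set
\[
A_y=e^{i(\phi_0-\phi_y)},\qquad B_y=\sum_xf(x)e^{i(2\phi_x-\phi_0-\phi_y)} .
\]
In the homogeneous environment, \eqref{e:form} gives
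\[
\|A_y-B_y\|^2=u(y)-2\sum_xf(x)G(x)u(y-x)+\sum_{x,x'}f(x)f(x')G(x,x')\av{S_xS_{x'}\bar S_0\bar S_y}_{\beta,h}.
\]
By the walk representation, the four-point function is at most
\[
(G(x)+m^2)u(y-x')+(G(x')+m^2)u(y-x).
\]
Sum over $y$, and use \eqref{e:loc} and Lemma~\ref{lem:f}. We find that $\sum_y\|A_y-B_y\|^2\le(\varepsilon+o(1))V\bar u$.

Passing to $J(y)$ changes the partition functions by bounded factors. By the last statement of Lemma~\ref{lem:form}, it therefore increases each norm by at most a constant factor. Apply Cauchy--Schwarz to $(A_y,A_y-B_y)$ in this environment, and then to the sum over $y$. For large $r$,
\[
\sum_y\Bigl|G_{J(y)}(0,y)-\sum_xf(x)G_{J'(y)}(0,x)G_{J(y)}(x,y)\Bigr|\ls\sqrt\varepsilon\,V^{1/2}.
\]
Values of $y$ in a fixed box contribute only $O(1)$. So by \eqref{e:loc} we may replace $G_{J'(y)}(0,x)$ by $G_{c,j}(0,x)$. We may also remove the profile $j$ from $G_{J(y)}(x,y)$. By \eqref{e:liph}, the cost is
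\[
\ls V^{1/2}\max_c\sum_xf(x)G_c(x)\bar G(x,c)\ls\varepsilon V^{1/2}.
\]
Thus, if $u_{j'}(x,y)$ is the two-point function with only the translate of $j'$ present,
\begin{equation}\label{e:mean}
\sum_y\Bigl|G_{J(y)}(0,y)-\sum_xf(x)G_{c,j}(0,x)u_{j'}(x,y)\Bigr|\ls\sqrt\varepsilon\,V^{1/2}.
\end{equation}

We use \eqref{e:mean} three times. First let $j=j'=1$. Then $u$ is close in $\ell^1$ to $\pi*u$, where $\pi=fG_c$ is a probability distribution with $\|\pi\|_2^2\le\varepsilon$. By (F3) and \eqref{e:pi},
\[
\|\pi*u-\bar u\|_1\le V^{1/2}\|\pi*u-\bar u\|_2\ls\varepsilon^{1/10}V^{1/2}.
\]
Since $\varepsilon$ is arbitrary, $\|u-\bar u\|_1=o(V^{1/2})$.

Next let $j'=1$. Then \eqref{e:one} holds up to an error $O(\sqrt\varepsilon V^{1/2})$, with $\sum_xf(x)G_{c,j}(0,x)$ in place of $\psi(j)$. These numbers lie in $[0,1]$ and do not depend on $r$, $s$ or $\eta$. They are therefore Cauchy as $\varepsilon\to0$, and we define $\psi(j)$ to be their limit.

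Finally, by the previous case with the two ends interchanged, $\sum_y|u_{j'}(x,y)-\psi(j')\bar u|=o(V^{1/2})$ for each fixed $x$. Inserting this into \eqref{e:mean} proves the general case.
\end{proof}

For $h=0$ and $j'=1$, the proposition gives
\begin{equation}\label{e:psi}
\chi^{-1}\sum_yG_{\beta j}(0,y)\to\psi(j).
\end{equation}

\subsection{Two walks leaving the modified region}

\begin{lemma}\label{lem:two}
Fix a profile $j$, sites $u,v$, and $L\ge1$, and let $h=0$. Let $\mu_r$ be the image of the measure $\chi^{-2}w_{\beta j}(\omega_1+\omega_2)$, on pairs of walks from $u$ and $v$, under the map to $(\ell_c)_{c\in\Lambda_L}$. There is a finite measure $\mu$, independent of $s$, such that
\[
\limsup_r\|\mu_r-\mu\|_{\rm TV}\ls s^{-2}.
\]
The constant does not depend on $j,u,v,L$.
\end{lemma}

\begin{proof}
Mark each jump independently with a fixed small probability $\varepsilon$. Pairs in which some walk has no mark have weight $\ls\chi/\varepsilon=o(\chi^2)$. Otherwise, cut each walk at its first marked jump. Call the pair of initial parts $\alpha$, and let $z_1,z_2$ be the sites reached by the marked jumps. By \eqref{e:kill}, the weight of $(z_1,z_2)$ is $\ls P_\varepsilon(z_1-u)P_\varepsilon(z_2-v)$.

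By \eqref{e:conv1}, the pairs whose continuations visit $\Lambda_L$ have weight $\ls L^d\varepsilon\chi^2$. Up to this error, we may compute the local times from $\alpha$ alone.

Put $\chi_\alpha(z)=\sum_yG_{\beta j,\alpha}(z,y)$. By \eqref{e:lip}, the total weight of the two continuations, given $\alpha$, is
\[
\chi_\alpha(z_1)\chi_\alpha(z_2)+O\bigl(\chi^2(G*G)(z_1-z_2)\bigr).
\]
By \eqref{e:conv1}, the error term integrates to $O(\chi^2(s^{-2}+\varepsilon^{1/4}))$.

For each fixed $\alpha$, its weight converges by \eqref{e:loc}, and $\chi_\alpha(z_i)/\chi$ converges by \eqref{e:psi}. The limits do not depend on $s$. The parts $\alpha$ with at most $n$ jumps form a compact set on which these quantities are bounded. By \eqref{e:kill} with $\varepsilon/2$, the parts with more than $n$ jumps have weight $\ls(1-\varepsilon/2)^n$. Dominated convergence therefore gives a measure $\mu^\varepsilon$, independent of $s$, with
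\[
\limsup_r\|\mu_r-\mu^\varepsilon\|_{\rm TV}\ls s^{-2}+L^d\varepsilon+\varepsilon^{1/4}.
\]
Since $s$ can be arbitrarily large, the measures $\mu^\varepsilon$ are Cauchy as $\varepsilon\to0$. Let $\mu$ be their limit.
\end{proof}

We also need continuity in the environment. Let $J'\le J$ have zero field, with $D_c$ as in \eqref{e:lip}. By (F1), $\iint_{u,v}w_{J'}\le\iint_{u,v}w_J$. Hence \eqref{e:mono} and cutting give
\begin{equation}\label{e:tv}
\iint_{u,v}|w_J-w_{J'}|\le2\iint_{u,v}(w_J-w_{J'})_+\ls\chi^2\sum_cD_c\bigl(G(u,c)+G(v,c)\bigr).
\end{equation}

\section{Proof of Proposition~\ref{prop:const}: The two constants}\label{sec:const}

In this section $h=0$ and $e$ is a neighbour of $0$. The bracket in \eqref{e:delta}, for $x=e$, depends on $\omega$ only through its local times. Call it $F_J(\ell)$, and let $F_J^L(\ell)=F_J(\ell\mathbf 1_{\Lambda_L})$. By \eqref{e:lip},
\begin{equation}\label{e:F}
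0\le F_J-F^L_J\ls\sum_{c\notin\Lambda_L}\ell_cG(c)^2,\qquad
F_J^L=\sum_{c\in\Lambda_L}\ell_cF_{J,c},\qquad 0\le F_{J,c}\ls G(c)^2,
\end{equation}
where $F_{J,c}=F^L_JG(c)^2/\sum_{b\in\Lambda_L}\ell_bG(b)^2$, with $0/0=0$. By \eqref{e:root} and \eqref{e:tail},
\begin{equation}\label{e:deltaL}
\delta_J(e)=\chi^{-2}\iint_{0,e}w_J-\sum_{c\in\Lambda_L}\chi^{-2}\iint_{c,c}w_JF_{J,c}+O(L^{-1/4}+s^{-2}).
\end{equation}

\begin{lemma}\label{lem:delta}
\emph{(i)} For each profile $j$, there is a number $p(j,e)=O(1)$, independent of $s$, such that $\delta_{\beta j}(e)=p(j,e)+O(s^{-2})+o(1)$. The constants do not depend on $j$.

\emph{(ii)} For $J'\le J$ and every $L$, with $D_b$ as in \eqref{e:lip},
\[
|\delta_J(e)-\delta_{J'}(e)|\ls L^{-1/4}+s^{-2}+\sum_{c\in\Lambda_L}G(c)^2\sum_bD_bG(c,b)+L^d\sum_bD_bG(b)^2 .
\]
\end{lemma}

\begin{proof}
(i) By \eqref{e:loc}, $F_{\beta j,c}$ converges pointwise and boundedly. Apply Lemma~\ref{lem:two} to each term of \eqref{e:deltaL}, and use $\sum_cG(c)^2\ls1$. This gives a number independent of $s$, with an error $O(L^{-1/4}+s^{-2})+o(1)$. These numbers are Cauchy as $L\to\infty$, because $s$ is arbitrary.

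(ii) In \eqref{e:deltaL}, first replace $w_J$ by $w_{J'}$ using \eqref{e:tv}. Then replace $F_J^L$ by $F_{J'}^L$. By \eqref{e:lip}, their difference is $\ls\sum_bD_bG(b)^2$. It vanishes unless the walk visits $\Lambda_L$, and such walks have weight $\ls L^d\chi^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:const}]
The first estimate is Lemma~\ref{lem:delta}(i), with $a=d\,p(1,e_1)$. Lemma~\ref{lem:gamma} shows that $a>0$.

For the second estimate, the walk representation gives
\[
g^\T=\frac2{V\chi^4}\int w(\omega)\bigl[\av{|M|^2}_\beta-\av{|M|^2}_{\beta,\omega}\bigr].
\]
Restoring the spins in $M$ to unit length changes the bracket by $O(\chi\sum_c\ell_c)$, and so changes $g^\T$ by $O(1/\chi)$. Let $J_t$, for $t\in[0,1]$, interpolate linearly from the homogeneous environment to the one depleted by $\omega$. Write $\beta(1-\kappa_x\kappa_y)=(\ell_x+\ell_y)q_{xy}$, where $q_{xy}\in[\beta/2,\beta]$. Differentiating in $t$, and using \eqref{e:root} and translation invariance, we obtain
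\begin{equation}\label{e:g}
g^\T=2\chi^{-2}\iint_{0,0}w(\omega_1+\omega_2)\sum_{e\sim0}q_{0e}\int_0^1\delta_{J_t}(e)\,dt+o(1).
\end{equation}

Under the measure $\chi^{-2}w$ in \eqref{e:g}, the integral of $\ell_b$ is $\ls G(b)$. For $n\ge4L$, replace $J_t$ by the environment built only from the local times in $\Lambda_n$. By Lemma~\ref{lem:delta}(ii), Cauchy--Schwarz and \eqref{e:tail}, the error in \eqref{e:g} is
\[
O(L^{-1/4}+s^{-2}+L^d/n).
\]
The new environment is $\beta$ times a profile which is determined by $t$ and $(\ell_c)_{c\in\Lambda_n}$. Lemmas~\ref{lem:two} and~\ref{lem:delta}(i), with dominated convergence under $\mu$, give bounded numbers $g_n$, independent of $s$, such that
\[
g^\T=g_n+O(L^{-1/4}+s^{-2}+L^d/n)+o(1).
\]
Let $n\to\infty$ along a subsequence on which $g_n\to g$, and then let $L\to\infty$. This proves the estimate.

It remains to show that $g>0$. The integrand in \eqref{e:g} is nonnegative. Apply Lemma~\ref{lem:delta}(ii) to the homogeneous environment and $J_t$, and use both conclusions of Lemma~\ref{lem:gamma}. For some $c_1>0$,
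\[
\chi^{-2}\iint_{0,0}w\,\delta_{J_t}(e)\ge c_1-C(L^{-1/4}+s^{-2}+L^dt).
\]
Fix $L$ large. The right side is then at least $c_1/2$ for all large $s$ and all $t$ in a fixed interval $[0,t_0]$. So $g^\T$ is bounded below uniformly in large $s$, and hence $g>0$.
\end{proof}

\section{Proof of Proposition~\ref{prop:energy}: The energy in a field}\label{sec:energy}

An error of order $s^{-2}$ is no longer acceptable. It would arise from closed walks of length of order $V^{1/2}$, which feel the field at leading order. To account for these walks, we expand around a higher temperature at which they are negligible.

Fix $s\ge s_0$ and $\eta\ge0$, and let $h=\eta V^{-3/4}$. Let $K\ge2s$ be a large integer, and put
\[
\beta'=\beta_K,\qquad\varepsilon=1-\beta'/\beta\asymp KV^{-1/2},\qquad G'=G^\T_{\beta'},\qquad P=\varepsilon G',\qquad L=N=K^8.
\]
Constants in this section may depend on $s$ and $\eta$. They do not depend on $K$ unless this is indicated. Write $w'$ for the weight at $(\beta',0)$ and $w_h$ for the weight at $(\beta,h)$. By monotonicity, $(1-\varepsilon)^nw_h\le w'$. From Section~\ref{sec:comp},
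\begin{equation}\label{e:P}
\|G'\|_1\ls V^{1/2}/K,\qquad\|G'*\bar G\|_\infty\ls1,\qquad\|P*P*\bar G\|_\infty\ls V^{-1/2}
\end{equation}
for large $r$.

\subsection{A gas of walks}

Let $\Psi=\exp(\varepsilon\beta E+h\re M)$, regarded as a power series in $S$ and $\bar S$ with nonnegative coefficients. Then $\av F_{\beta,h}=\av{F\Psi}_{\beta'}/\av\Psi_{\beta'}$. For a walk $\omega$ from $x$ to $y$, put $\partial_\omega=\partial^2/\partial S_x\partial\bar S_y$. The walk representation, applied to each monomial of a series $H$, gives
\begin{equation}\label{e:wick}
\av H_{\beta'}=\sum_{k\ge0}\frac1{k!}\int w'(\omega_1+\dots+\omega_k)\,(\partial_{\omega_1}\cdots\partial_{\omega_k}H)(0).
\end{equation}
For $H=\Psi$ all terms are nonnegative. After normalisation, they define a random finite collection $\Acal$ of walks, whose expectation we denote by $\E$. We have
\[
\frac{\partial_\omega\Psi}\Psi=\bar\Phi_x\Phi_y+\frac{\varepsilon\beta}2\mathbf 1_{x\sim y},\qquad
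\Phi_y=\frac{\varepsilon\beta}2\sum_{y'\sim y}S_{y'}+\frac h2 .
\]
For walks $\omega_1,\omega_2$ from $u,v$, with endpoints $x,y$ and with $n$ jumps in total, define
\[
\nu_h^{u,v}(F)=\iint_{u,v}F\,(1-\varepsilon)^nw_h(\omega_1+\omega_2)\,
\Bigl\langle\bar\Phi_x\Phi_y+\frac{\varepsilon\beta}2\mathbf 1_{x\sim y}\Bigr\rangle_{\beta,h,\omega_1+\omega_2}.
\]
We claim that
\begin{align}
\E\sum_{\omega\in\Acal}\ell_c(\omega)F(\omega)&=\nu_h^{c,c}(F),\label{e:gas1}\\
G^\T_{\beta,h}(e_1)&=\E\,G_{\beta',\Acal}(0,e_1)+\nu_h^{0,e_1}(1).\label{e:gas2}
\end{align}
For \eqref{e:gas1}, single out one walk in \eqref{e:wick}, resum the others, and use \eqref{e:root}. For \eqref{e:gas2}, take $H=S_0\bar S_{e_1}\Psi$. The derivatives which act on $S_0$ and $\bar S_{e_1}$ belong either to the same walk or to two different walks. These alternatives give the two terms.

Since $h\ls\varepsilon V^{-1/4}$, the expectation in the definition of $\nu_h^{u,v}$ is $\ls W(x-y)$, where $W(x)=\varepsilon^2\bar G(x)+\varepsilon\mathbf 1_{x\sim0}$. By \eqref{e:P}, $\|G'*W*G'\|_\infty\ls\varepsilon$. Hence $\E\,\ell_c(\Acal)\ls\varepsilon$.

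Now single out two walks in \eqref{e:wick}, with ends $x_1,y_1$ and $x_2,y_2$. By the walk representation, the expectation of $\Psi^{-1}\partial_{\omega_1}\partial_{\omega_2}\Psi$ is
\[
\ls W(x_1-y_1)W(x_2-y_2)+W(x_1-y_2)W(x_2-y_1).
\]
Cutting each walk at its first visit to $\Lambda_L$, we see that the expected number of pairs of distinct walks in $\Acal$ which both visit $\Lambda_L$ is at most $C_K\varepsilon^2=o(V^{-1/2})$.

Apply \eqref{e:F} to the homogeneous model at $\beta'$, and call the resulting functions $F^L$ and $F_c$. They do not depend on $s$ or $h$, and $\sum_c\sup F_c\ls1$. By \eqref{e:tail} at $\beta'$, the truncation to $\Lambda_L$ costs $O(\varepsilon(L^{-1/4}+K^{-2}))=O(V^{-1/2}/K)$ in expectation. Also, $F^L(\Acal)=\sum_{\omega\in\Acal}F^L(\omega)$ unless two walks visit $\Lambda_L$. Since $F^L\le1$, the error in this identity is at most twice the number of such pairs. From \eqref{e:gas1}--\eqref{e:gas2} we conclude that, for large $r$,
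\begin{equation}\label{e:expand}
G^\T_{\beta,h}(e_1)=G'(e_1)+\nu_h^{0,e_1}(1)-\sum_{c\in\Lambda_L}\nu_h^{c,c}(F_c)+O(V^{-1/2}/K).
\end{equation}

\subsection{Dependence on the field}

\begin{lemma}\label{lem:nu}
Fix $u,v$. Let $F$ be a function of the two walks, with $|F|\le1$, which may depend on $r$ and $K$ but not on $s$ or $\eta$. There are numbers $c_r(F)$, independent of $s$ and $\eta$ and bounded by a constant depending only on $d$, such that for large $r$,
\[
\nu_h^{u,v}(F)-\nu_0^{u,v}(F)=c_r(F)V^{-2}\bigl(\av{|M|^2}_{\beta,h}-\av{|M|^2}_\beta\bigr)+O(V^{-1/2}/K).
\]
The constant in the error term does not depend on $u$, $v$ or $F$.
\end{lemma}

\begin{proof}
Write $\omega=\omega_1+\omega_2$ and $|\omega|=\sum_c\ell_c$. The weight $(1-\varepsilon)^nw_h(\omega)$ equals $(\beta'/2)^n$ times the ratio $R=Z(J^\omega)/Z(J)$ at the parameters $(\beta,h)$.

We first bound the dependence of $R$ on these parameters. Interpolate between $J$ and $J^\omega$. Since the field changes each $\av{\cos\theta_e}$ on a lattice edge by at most $m^2$, removing the field changes $\log R$ by $O((m^2+hm)|\omega|)$. In zero field, \eqref{e:lip} gives $|\partial_\beta\log R|\ls\|G\|_2^2|\omega|$. Let $w_*$ be the weight obtained by evaluating $R$ at $(\beta_{s_0},0)$. Both $w_*$ and $(1-\varepsilon)^nw_h$ are at most $w'$, so
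\begin{equation}\label{e:wstar}
|(1-\varepsilon)^nw_h-w_*|\ls V^{-1/2}|\omega|\,w' .
\end{equation}
By cutting, the factor $|\omega|$ adds one convolution with $G'$ to any bound. It therefore costs a factor $V^{1/2}/K$.

Now expand the expectation in $\nu_h^{u,v}$. The terms in which $\Phi$ or $\bar\Phi$ contributes $h/2$ are $\ls(h^2+\varepsilon hm)\|G'\|_1^2\ls V^{-1/2}/K$. By \eqref{e:wstar}, the term with $\mathbf 1_{x\sim y}$ depends on $h$ only through an error
\[
\ls\varepsilon V^{-1/2}\|G'*G'*G'\|_\infty\ls\varepsilon^{-1}V^{-1/2}\|P*P*\bar G\|_\infty\ls V^{-1/2}/K .
\]
In the remaining term, use \eqref{e:wstar} and $\varepsilon\beta=KV^{-1/2}(1+O(1/K))$. By \eqref{e:P}, this term equals
\begin{equation}\label{e:main}
\frac{K^2}{4V}\iint_{u,v}F\,w_*(\omega)\sum_{x'\sim x,\;y'\sim y}\av{\bar S_{x'}S_{y'}}_{\beta,h,\omega}+O(V^{-1/2}/K).
\end{equation}
Only the last expectation in the integral depends on $s$ or $h$.

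Pairs in which a walk has fewer than $N$ jumps contribute at most $C_K\varepsilon^2\|G'*\bar G\|_\infty=o(V^{-1/2})$, and we discard them. The \emph{tip} of $\omega_1$ consists of its last $N$ sites and holding times, seen from $x'$. The tip of $\omega_2$ is defined in the same way from $y'$.

We next remove from the expectation in \eqref{e:main} all local time except that of the two tips. Use \eqref{e:liph}. If $\omega_1$ visits $c$ before its tip, then it makes at least $N$ jumps after its first visit to $c$. The cost of removing all such sites is therefore
\[
\ls\sum_{c,y}P(c-u)P(y-v)\bar G(c,y)\sum_xG'_{\ge N}(x-c)\bar G(x,c)
\ls V^{-1/2}\|G'_{\ge N}\|_2\ls V^{-1/2}/K,
\]
by \eqref{e:P} and by \eqref{e:tail} at $\beta'$. The same bound applies to $\omega_2$.

The two tips define profiles $j$ and $j'$ centred at $x'$ and $y'$. Let $\kappa,\kappa'$ be the lengths of the two spins at these centres, each computed from its own tip. Cut each walk just before its tip. Since $\|P*P\|_\infty\ls K^2/V$, the joint measure of the two tips and of $x'-y'$ in \eqref{e:main} is at most $C_K$ times a product measure. Its factors are a fixed finite measure on pairs of tips and the uniform distribution on $\T$. In particular, overlapping tips contribute $O(C_K/V)$.

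Proposition~\ref{prop:one} applies to each fixed pair of tips, and the left side of \eqref{e:one} is $O(V^{1/2})$ uniformly in the profiles. By dominated convergence, we may thus replace the expectation in \eqref{e:main} by
\[
\kappa\kappa'\psi(j)\psi(j')\,V^{-2}\av{|M|^2}_{\beta,h},
\]
at a cost $o(V^{-1/2})$. Define $c_r(F)$ to be the resulting coefficient of $V^{-2}\av{|M|^2}_{\beta,h}$. It does not involve $s$ or $h$, and $|c_r(F)|\ls K^2V^{-1}\|G'\|_1^2\ls1$. Subtracting the same formula for $h=0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Subtract \eqref{e:expand} for $h=0$ from \eqref{e:expand} for $h=\eta V^{-3/4}$. Apply Lemma~\ref{lem:nu} to each term, and use $\sum_c\sup F_c\ls1$. We obtain uniformly bounded numbers $a_{r,K}$, independent of $s$ and $\eta$, such that
\[
\limsup_r\Bigl|dV^{1/2}\bigl(G^\T_{\beta,h}(e_1)-G^\T_\beta(e_1)\bigr)
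-a_{r,K}\bigl(\av{|X|^2}_{\beta,h}-\av{|X|^2}_\beta\bigr)\Bigr|\le\frac{C(s,\eta)}K
\]
whenever $K\ge2s$. Choose a subsequence of periods along which $a_{r,K}$ converges for every $K$. Then let $K\to\infty$ along a subsequence on which these limits converge, and call the limit $a'$. This proves the proposition, and completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:chi}.
\end{proof}

\end{document}
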